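\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\g}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

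\title[Fourier coefficients and rational orbit closures]{Fourier coefficients of ordinary cusp forms and rational orbit closures over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70; Secondary 11F30, 22E55}
\keywords{Fourier coefficients, rational nilpotent orbits, function fields, Steinberg representation, $p$-adic measures, Slodowy slices}

\begin{document}

\begin{abstract}
Let $G$ be a quasi-split semisimple group over a global function field
whose characteristic $p$ exceeds the Coxeter number. Let $\pi$ be a
globally generic cuspidal representation that is Steinberg, or more
generally ordinary, at one place. We prove that $\pi$ has a nonzero
Fourier coefficient for every rational nilpotent orbit whose Slodowy
slice meets the regular orbit of a nonzero Whittaker coefficient of
$\pi$. If $G$ is adjoint, this is every rational nilpotent orbit.
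For adjoint $G$ we also show that, up to rescaling the character,
cuspidality is the only obstruction to the nonvanishing of a unipotent
period of $\pi$.

The ordinary component turns a cusp form into a $p$-adically bounded
measure on a compact unipotent quotient. Modulo any power of $p$, the
periods in a polynomial family are then polynomial functions of the
parameter, and such a function cannot be nonzero at the origin alone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}

\subsection{Background and main result}

Let $K$ be a global function field of characteristic $p$, with ring of
adeles $\A$, and fix a nontrivial character $\psi$ of $\A/K$. Let $G$ be
a quasi-split semisimple $K$-group with Borel subgroup $B=TU$ and
opposite Borel subgroup $B^-=TU^-$. Write $\g$, $\fu$, $\fu^-$ for the
$K$-points of the Lie algebras of $G$, $U$, $U^-$. We assume throughout
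that \emph{$p$ is larger than the Coxeter number of every simple factor
of $G_{\overline K}$}. A rational orbit is a $G(K)$-orbit in $\g$. A
cuspidal representation is an irreducible subrepresentation $\pi$ of the
space of cusp forms on $G(K)\backslash G(\A)$.

A nilpotent element $f\in\g$ has a Slodowy slice $S_f$, and it defines a
Fourier coefficient $\cF_f$, which is a linear functional on automorphic
forms. A generic linear form $\theta$ on $\fu$ corresponds to a regular
nilpotent element $s_\theta$, whose Fourier coefficient is the Whittaker
coefficient $W_\theta$. These definitions are recalled in
Section~\ref{sec:setup}.

The corresponding local objects are well understood. Deng
\cite[Theorem~1.1]{Deng} proved that a finite length representation of a
$p$-adic reductive group has a generalized Whittaker model for $f$ exactly
when $f$ lies in its wave-front set. This extends work of M{\oe}glin and
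Waldspurger \cite{MW87} and of G\'omez, Gourevitch and Sahi
\cite[Theorem~E]{GGS17}. It implies that if a rational orbit carries a
model and meets $S_f$, then $f$ carries a model too.

The global question is whether $\cF_s\ne0$ implies $\cF_f\ne0$ when the
rational orbit of $s$ meets $S_f$. The local theorem does not answer it,
because $\cF_f$ is one particular vector in a space of equivariant
functionals that is usually infinite-dimensional. The standard tool for
comparing Fourier coefficients is root exchange, as in
\cite[Theorem~C]{GGS17}. The geometric condition under which it compares
two different orbits fails whenever the smaller orbit is distinguished
\cite[Remark~1.2.1]{GGS17}. Even the step from the regular to the
subregular orbit has arithmetic content. Over number fields, Jiang and
Zhang \cite{JZ20} carry it out for $\mathrm U_{2,2}$ and deduce the
nonvanishing of a twisted central $L$-value. Their corresponding result
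in higher rank is conditional.

We answer the question for regular $s$ and all $G$, under one local
hypothesis. Let $v$ be a place of $K$. For a smooth character $\chi$ of
$T(K_v)$, let
\[
 I(\chi)=\{\phi:G(K_v)\to\C\ \text{smooth}:
 \phi(bg)=\chi(b)\phi(g)\ \text{for }b\in B^-(K_v)\}
\]
be the \emph{unnormalized} principal series. We call $\pi$
\emph{ordinary at $v$} if $\pi_v$ is a quotient of some $I(\chi)$ with
$|\chi|_p=1$. Here $|\cdot|_p$ is some extension to $\C$ of the $p$-adic
absolute value. The main example is the Steinberg representation, which
is a quotient of $I(1)$. Another is a place of good ordinary reduction for
the form attached to an elliptic curve over $K$.

\begin{theorem}\label{thm:main}
Let $\pi$ be a cuspidal representation of $G(\A)$ that is ordinary at
some place, and suppose that $W_\theta$ is nonzero on $\pi$. For every
nilpotent $f\in\g$,
\[
 \Ad(G(K))s_\theta\cap S_f\ne\varnothing
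 \quad\Longrightarrow\quad
 \cF_f|_\pi\ne0 .
\]
\end{theorem}

The method applies to general unipotent periods. A \emph{unipotent datum}
is a pair $(\fn,\xi)$, where $\fn\subset\fu$ is a Lie subalgebra over $K$
and $\xi$ is a linear form on $\fn$ vanishing on $[\fn,\fn]$. With
$N=\exp\fn$, its period is
\[
 \cP_{\fn,\xi}(\varphi)=\int_{N(K)\backslash N(\A)}
 \varphi(n)\,\psi(\xi(\log n))^{-1}\,dn .
\]
Let $T_{\rm ad}$ be the image of $T$ in the adjoint group. The groups
$B(K)$ and $T_{\rm ad}(K)$ act on unipotent data by conjugation. We call
$\pi$ \emph{generic} if some $W_\theta$ is nonzero on $\pi$.

\begin{theorem}\label{thm:periods}
Let $\pi$ be a generic cuspidal representation that is ordinary at some
place. For a unipotent datum $(\fn,\xi)$, the following are equivalent:
\begin{enumerate}
\item $\ker\xi$ does not contain the nilradical of any proper parabolic
$K$-subgroup containing $B$;
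\item $\cP_{\tau\cdot(\fn,a\xi)}$ is nonzero on $\pi$ for some
$\tau\in T_{\rm ad}(K)$ and some $a\in K^\times$;
\item for some $\tau\in T_{\rm ad}(K)$, the period
$\cP_{\tau\cdot(\fn,a\xi)}$ is nonzero on $\pi$ for infinitely many
squares $a\in K^\times$.
\end{enumerate}
If $G$ is adjoint, one can take $\tau=1$.
\end{theorem}

Apart from the scalar $a$, this is a global counterpart of the local
conjecture of Liu and Prasad \cite[Conjecture~1.1]{LP26}. For nilpotent
orbits the scalar can be absorbed.

\begin{corollary}\label{cor:all}
Let $\pi$ be a generic cuspidal representation that is ordinary at some
place. Every nilpotent $G_{\rm ad}(K)$-orbit in $\g$ contains an element
$f$ with $\cF_f|_\pi\ne0$. In particular, if $G$ is adjoint, then $\pi$
has a nonzero Fourier coefficient for every rational nilpotent orbit.
\end{corollary}

For example, on $\mathrm{SU}_{n,n}$ such a $\pi$ has a nonzero subregular
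coefficient for every $n$. On split $\mathrm{SO}_{2n+1}$ it has a nonzero
Bessel period for every quadratic extension of $K$. On the split groups
$G_2$, $F_4$ and $E_8$ it has a nonzero coefficient for every \'etale
$K$-algebra of degree $3$, $4$ and $5$, respectively. These algebras
classify the rational forms of the orbits $G_2(a_1)$, $F_4(a_3)$ and
$E_8(a_7)$.

For Steinberg components we also obtain a statement that does not assume
genericity. Let $R\subset K$ be the ring of elements integral away from
$v$. Let $\g=\bigoplus_j\g_j$ be the grading attached to $f$, and let
$\xi_x$ denote pairing with $x$ under the Killing form.

\begin{theorem}\label{thm:steinberg}
Let $\pi$ be a cuspidal representation such that $\pi_v$ is Steinberg, and
let $f\in\g$ be nilpotent. The geometric orbit of $f$ contains a rational
element $x$ with $\cF_x|_\pi\ne0$ if and only if the constant term along
$\exp\g_{\ge3}$ is nonzero on $\pi$. In that case there are
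$x_0\in\g_{-2}$, an $R$-lattice $\mathcal L\subset\g_{-2}$ and $\kappa>0$
with the following property. For every finite subgroup
$V\subset\mathcal L$, the period $\cP_{\g_{\ge2},\xi_x}$ is nonzero on
$\pi$ for at least $\kappa|V|$ elements $x\in x_0+V$.
\end{theorem}

We do not settle the global question in general. The method says nothing
about number fields or about representations with no ordinary component.
For nonregular $s$ it gives only the partial answer in
Theorem~\ref{thm:steinberg}.

\subsection{The argument}

Put $F=K_v$. Functions supported on the open Bruhat cell give a map
$C_c^\infty(U(F))\to\pi_v$. Fix a vector at the other places and evaluate
the resulting cusp forms at the identity. This defines a distribution
$\bar\mu$ on a compact quotient $\Gamma\backslash U(F)$. A cusp form takes
only finitely many values and $\chi$ takes unit values, so $\bar\mu$ is
bounded for $|\cdot|_p$ (Proposition~\ref{prop:bounded}). Unipotent
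periods are the values of $\bar\mu$ on Poincar\'e series.

Now let $(\fn_t,\xi_t)$ depend polynomially on a parameter $t\in R$. In
characteristic $p$ the lattice $R$ has a compact open complement in $F$,
so taking integral parts is an additive operation. As a result the
Poincar\'e series have the form $u\mapsto\zeta^{P_u(t)}$, where
$\zeta=e^{2\pi i/p}$ and $P_u:R\to\Fp$ is a polynomial map whose degree is
bounded independently of $u$ (Proposition~\ref{prop:phase}). Iterated
differences in $t$ of such functions tend uniformly to zero for
$|\cdot|_p$. Since $\bar\mu$ is bounded, a period that is nonzero at $t=0$
must be nonzero for a positive proportion of all $t$
(Theorem~\ref{thm:semicontinuity}).

Finally, conjugation by the principal cocharacter degenerates a suitable
datum to the restriction of a Whittaker datum. The period of the limit is
nonzero, so the period of the original datum is nonzero after rescaling.
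For Theorem~\ref{thm:main} we first move the given point of the slice into
general position along a rational curve.

\subsection{Comparison with the local proofs}

The proof in \cite{Deng} uses the Slodowy slice and its contracting
$\mathbb G_m$-action to construct a test function with nonnegative Fourier
transform, and concludes with the local character expansion. We use the
same slice and the same action. Positivity is replaced by a congruence
modulo a power of $p$.

Liu and Prasad \cite{LP26} prove their conjecture for $\mathrm{GL}_n$ and,
using the open cell, for the Steinberg representation. The first step in
our proof of Theorem~\ref{thm:periods}, which extends $\xi$ while avoiding
finitely many affine subspaces, is the one they use for $\mathrm{GL}_n$.

\subsection{Relation to earlier work on $p$-adic measures}

It is classical that ordinary eigenforms give bounded measures
\cite{MSD74}. Over function fields, harmonic cochains have long been
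viewed as measures on the boundary of the tree; see \cite{Tei91}, and see
\cite{PW} for Fourier expansions of harmonic cochains in higher rank.
Lemma~\ref{lem:cube} is a standard divisibility estimate of
Chevalley--Warning type \cite{Ax64}. The functions it produces modulo
powers of $p$ are the nonclassical polynomials of \cite{TZ12}. As far as
we know, the resulting semicontinuity of automorphic periods and its use
for comparing nilpotent orbits are new.

\subsection{Organization}

Section~\ref{sec:setup} fixes the conventions.
Section~\ref{sec:measure} constructs the bounded measure.
Section~\ref{sec:families} computes the Poincar\'e series of a polynomial
family, and Section~\ref{sec:semicontinuity} proves the semicontinuity
theorem and Theorem~\ref{thm:steinberg}.
Section~\ref{sec:degeneration} proves Theorem~\ref{thm:periods} and
Corollary~\ref{cor:all}. Section~\ref{sec:slices} proves
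Theorem~\ref{thm:main}.

\section{Unipotent periods and Fourier coefficients}\label{sec:setup}

\subsection{The exponential map and Whittaker coefficients}

By the hypothesis on $p$, the Killing form $\langle\ ,\ \rangle$ is
nondegenerate and $U$ has nilpotency class less than $p$. There is a
canonical $B$-equivariant isomorphism of $K$-varieties from the Lie
algebra of $U$ onto $U$, written $\exp$, under which the group law is the
Baker--Campbell--Hausdorff product \cite[\S5]{Seitz00}. The coefficients
of this product lie in $\Fp$.

Cusp forms are left $G(K)$-invariant and $\pi$ is stable under right
translation. Hence the nonvanishing of $\cP_{\fn,\xi}$ on $\pi$ depends
only on the $B(K)$-conjugacy class of $(\fn,\xi)$.

Let $\fu=\bigoplus_{i\ge1}\fu^{(i)}$ be the grading by the height of
roots. Let $\lambda$ be the sum of the positive coroots. It is a
$K$-cocharacter of $T$, and $\lambda(t)$ acts on $\fu^{(i)}$ by $t^{2i}$.
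For a linear form $\eta$ on $\fu$, let $\eta^{(1)}$ be the form that
agrees with $\eta$ on $\fu^{(1)}$ and vanishes on the other $\fu^{(i)}$.

Let $\Delta$ be the set of Galois orbits of simple roots. Then
$\fu^{(1)}=\bigoplus_{\alpha\in\Delta}\fu_\alpha$, where $\fu_\alpha$ is a
line over a finite separable extension $K_\alpha$ of $K$. Moreover
$T_{\rm ad}(K)=\prod_\alpha K_\alpha^\times$ acts on these lines by
multiplication. A form $\theta=\theta^{(1)}$ is \emph{generic} if it is
nonzero on every $\fu_\alpha$. It is then nonzero on every simple root
space over $\overline K$. The group $T_{\rm ad}(K)$ acts transitively on
the generic forms. For generic $\theta$ we put
$W_\theta=\cP_{\fu,\theta}$.

For $x\in\g$, write $\xi_x=\langle x,\cdot\rangle$, restricted to $\fu$ or
to a subalgebra as the context requires. For $y\in\fu^-$ put
$\theta_y=\xi_y^{(1)}$. For generic $\theta$, let $s_\theta\in\fu^-$ be
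the element of height $-1$ with $\xi_{s_\theta}=\theta$. It is regular
nilpotent.

\subsection{The Fourier coefficient of a nilpotent element}

Let $f\in\g$ be nilpotent. It has an associated cocharacter defined over
$K$ \cite[Theorem~26]{McNinch}. Let $\nu$ be its inverse, and let
$\g=\bigoplus_j\g_j$ be the grading defined by $\nu$. Then $f\in\g_{-2}$
and
\begin{equation}\label{eq:lefschetz}
 [f,\g_j]=\g_{j-2}\qquad(j\le0);
\end{equation}
see \cite[\S5]{Jantzen}. After conjugating by $G(K)$, we assume that $\nu$
is a dominant cocharacter of $T$. It then depends only on the geometric
orbit of $f$. Let $G_0$ be the centralizer of $\nu$. By
\eqref{eq:lefschetz}, the geometric $G_0$-orbit of $f$ is open in
$\g_{-2}$.

The pair $(\g_{\ge2},\xi_f)$ is a unipotent datum, and we define
\[
 \cF_f=\cP_{\g_{\ge2},\xi_f}.
\]
Since $\Ad(\nu(t))f=t^{-2}f$, we have
\begin{equation}\label{eq:conic}
 \cP_{\g_{\ge2},\,t^{-2}\xi_f}|_\pi\ne0
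 \quad\Longleftrightarrow\quad \cF_f|_\pi\ne0
 \qquad(t\in K^\times).
\end{equation}
The Slodowy slice is $S_f=f+\mathfrak s$, where $\mathfrak s$ is a graded
complement to $[\g,f]$ in $\g$. We use only the following consequence of
\eqref{eq:lefschetz}:
\begin{equation}\label{eq:slice}
 S_f\subset f+\g_{\ge-1}.
\end{equation}

\subsection{The open cell}

From now on $\pi=\pi_v\otimes\pi^v$ is cuspidal and ordinary at $v$. Put
$F=K_v$. Fix $\chi$, the absolute value $|\cdot|_p$, and a surjection
$I(\chi)\to\pi_v$ as in the definition.

For $\Phi\in C_c^\infty(U(F))$, consider the element of $I(\chi)$
supported on $B^-(F)U(F)$ whose value at $bu$ is $\chi(b)\Phi(u^{-1})$.
Let $j(\Phi)$ be its image in $\pi_v$. Write $(u\Phi)(x)=\Phi(u^{-1}x)$.
For $u\in U(F)$, $a\in T(F)$ and a compact open subgroup $C\subset U(F)$,
the definitions give
\begin{equation}\label{eq:open-cell}
 \pi_v(u)j(\Phi)=j(u\Phi),\qquad
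 \pi_v(ua)j(\one_C)=\chi(a)\,j(\one_{uaCa^{-1}}).
\end{equation}
Define the $U(\A)$-stable subspace
\[
 \pi^\circ=j\bigl(C_c^\infty(U(F))\bigr)\otimes\pi^v\subset\pi .
\]

\begin{lemma}\label{lem:open-cell}
If $W_\theta$ is nonzero on $\pi$, then it is nonzero on $\pi^\circ$. If
$\pi_v$ is Steinberg and $\chi=1$, then $\pi^\circ=\pi$.
\end{lemma}

\begin{proof}
Choose $\varphi^v\in\pi^v$ such that
$W_\theta(\,\cdot\otimes\varphi^v)$ is nonzero on $\pi_v$. This functional
pulls back to a nonzero Whittaker functional on $I(\chi)$. The quotient of
$I(\chi)$ by the functions supported on the open cell has no Whittaker
functional \cite[\S1]{CS80}. Indeed, for each smaller Bruhat cell, the
generic character is nontrivial on the stabilizer in $U(F)$ of a point of
that cell. This proves the first assertion. The second is the open cell
realization of the Steinberg representation \cite[\S3]{BS76}.
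\end{proof}

\section{Ordinary vectors and bounded measures}\label{sec:measure}

Let $\A^v$ be the ring of adeles away from $v$, and let
$\widehat R\subset\A^v$ be the subring of integral adeles. Thus
$R=K\cap\widehat R$.

Fix $\varphi^v\in\pi^v$. Let $\Lambda\subset\fu$ be a free $R$-module
spanning $\fu$ such that $[\Lambda,\Lambda]\subset\Lambda$ and such that
the compact open subgroup
\[
 J=\exp(\Lambda\otimes_R\widehat R)\subset U(\A^v)
\]
fixes $\varphi^v$. Any free $R$-module spanning $\fu$ has these properties
after multiplication by a suitable nonzero element of $R$. The group
$\Gamma=\exp\Lambda=U(K)\cap J$ is discrete and cocompact in $U(F)$.

For $\Phi\in C_c^\infty(U(F))$, define
\[
 \varphi_\Phi=j(\Phi)\otimes\varphi^v\in\pi,\qquad
 \mu(\Phi)=\varphi_\Phi(1).
\]

\begin{proposition}\label{prop:bounded}
There are a linear functional $\bar\mu$ on
$C^\infty(\Gamma\backslash U(F))$ and a constant $M$ such that
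\begin{equation}\label{eq:descent}
 \bar\mu\Bigl(\sum_{\gamma\in\Gamma}\gamma\Phi\Bigr)=\mu(\Phi)
 \qquad\bigl(\Phi\in C_c^\infty(U(F))\bigr)
\end{equation}
and
\begin{equation}\label{eq:bounded}
 |\bar\mu(E)|_p\le M\max_u|E(u)|_p
 \qquad\bigl(E\in C^\infty(\Gamma\backslash U(F))\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Fix a compact open subgroup $C\subset U(F)$. Over a function field, a cusp
form on a semisimple group has compact support modulo $G(K)$
\cite[I.2.9]{MW95}. Hence $\varphi_{\one_C}$ takes finitely many values.
Let $M$ bound their absolute values for $|\cdot|_p$. By
\eqref{eq:open-cell},
\[
 |\mu(\one_{uaCa^{-1}})|_p=|\chi(a)^{-1}\varphi_{\one_C}(ua)|_p\le M
 \qquad(u\in U(F),\ a\in T(F)).
\]
The groups $aCa^{-1}$ form a neighborhood basis of the identity. So every
$\Phi$ is a linear combination of indicator functions of disjoint cosets
of one such group, and the coefficients are values of $\Phi$. The
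ultrametric inequality gives $|\mu(\Phi)|_p\le M\max|\Phi|_p$.

Let $\gamma\in\Gamma$, with components $\gamma_v\in U(F)$ and
$\gamma^v\in J$. Then
\[
 \mu(\gamma\Phi)=\varphi_\Phi(\gamma_v)
 =\varphi_\Phi((\gamma^v)^{-1})=\varphi_\Phi(1)=\mu(\Phi).
\]
Choose a compact open set $\Omega$ with
$U(F)=\coprod_{\gamma\in\Gamma}\gamma\Omega$, and put
$\bar\mu(E)=\mu(\one_\Omega E)$. This functional satisfies
\eqref{eq:bounded}. By the invariance of $\mu$,
\[
 \sum_\gamma\mu(\one_\Omega\cdot\gamma\Phi)
 =\sum_\gamma\mu(\one_{\gamma^{-1}\Omega}\Phi)=\mu(\Phi),
\]
which is \eqref{eq:descent}.
\end{proof}

\section{Polynomial families and their Poincar\'e series}\label{sec:families}

\subsection{Families of unipotent data}

Let $t=(t_1,\dots,t_k)$ be variables, and put $\fu[t]=\fu\otimes K[t]$ and
$n=\dim\fu$. A \emph{polynomial family} consists of a $K[t]$-basis
$b_1,\dots,b_n$ of $\fu[t]$, an integer $0\le l\le n$, and a $K[t]$-linear
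form $\xi:\fn_l\to K[t]$. Here $\fn_j$ denotes the span of
$b_1,\dots,b_j$. We require that
\begin{equation}\label{eq:chain}
 [\fn_l,\fn_l]\subset\ker\xi\subset\fn_l,\qquad
 [\fn_j,\fn_j]\subset\fn_{j-1}\quad(l<j\le n).
\end{equation}
Specializing $(\fn_l,\xi)$ at $t\in K^k$ gives a unipotent datum, which we
denote by $(\fn(t),\xi_t)$. We write $N_t=\exp\fn(t)$ and
$\cP_t=\cP_{\fn(t),\xi_t}$.

In a nilpotent Lie algebra, every proper subalgebra is an ideal in a
subalgebra of dimension one larger. So a fixed subalgebra, together with
forms depending polynomially on $t$, always gives a polynomial family. In
one variable the subalgebra may also move.

\begin{lemma}\label{lem:saturation}
Let $k=1$, and let $\mathfrak m$ be a subalgebra of $\fu\otimes K(t)$ of
dimension $l$. There is a basis $b_1,\dots,b_n$ of $\fu[t]$ with
$\fn_l=\mathfrak m\cap\fu[t]$ and $[\fn_j,\fn_j]\subset\fn_{j-1}$ for
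$l<j\le n$.
\end{lemma}

\begin{proof}
Choose subalgebras
$\mathfrak m=\mathfrak m_l\subset\dots\subset\mathfrak m_n=\fu\otimes K(t)$,
each an ideal of codimension one in the next. Put
$\fn_j=\mathfrak m_j\cap\fu[t]$. The modules $\fn_l$ and $\fn_j/\fn_{j-1}$
are finitely generated and torsion-free over the principal ideal domain
$K[t]$. They are therefore free, and their bases lift to the required
basis.
\end{proof}

Fix a polynomial family and put $r=n-l$. For $l<j\le n$, the coefficient
of $b_j$ in the logarithm is a homomorphism from $\exp\fn_j$ to the
additive group, with kernel $\exp\fn_{j-1}$. This follows from
\eqref{eq:chain}. By descending induction on $j$, for $t\in K^k$ every
$u\in U(F)$ can be written uniquely as
\begin{equation}\label{eq:coordinates}
 u=\exp(Y)\exp(x_{l+1}b_{l+1}(t))\cdots\exp(x_nb_n(t)),
 \qquad Y=\sum_{i\le l}y_ib_i(t).
\end{equation}
The same induction can be carried out over a polynomial ring. It shows
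that $y_i$ and $x_j$ are given by fixed polynomials, with coefficients in
$K$, in $t$ and the coordinates of $\log u$. We write
$x(t,u)=(x_{l+1},\dots,x_n)\in F^r$. We also record the effect of left
multiplication by $g\in\exp(\fn_j(t)\otimes F)$, for $j>l$:
\begin{equation}\label{eq:triangular}
 \begin{aligned}
 x_i(t,gu)&=x_i(t,u)\qquad(i>j),\\
 x_j(t,gu)&=x_j(t,u)+(\text{coefficient of }b_j(t)\text{ in }\log g).
 \end{aligned}
\end{equation}

\subsection{Integral normalization}\label{subsec:normalization}

Fix $\varphi^v\in\pi^v$. Choose a nonzero ideal $\fa\subset R$ such that
$\psi$ is trivial on $\fa\widehat R$. Since $\psi$ is trivial on $K$, its
component $\psi_v$ is trivial on $\fa$.

Multiply all the $b_i$ by a suitable nonzero element of $R$. This does not
change the data $(\fn(t),\xi_t)$. We may thus assume that
$\Lambda=\bigoplus_iRb_i(0)$ is as in Section~\ref{sec:measure}, and that
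$\xi_0(b_i(0))\in\fa$ for $i\le l$.

The matrix expressing the $b_i(t)$ in terms of the $b_i(0)$ is invertible
over $K[t]$, and it is the identity at $t=0$. Replace $t$ by $ct$ for a
suitable nonzero $c\in R$. Then this matrix and its inverse have entries
in $R[t]$, and the polynomials $\xi(b_i)$ have coefficients in $\fa$.
Hence, for every $t\in R^k$,
\begin{equation}\label{eq:integral}
 \Lambda=\bigoplus_iRb_i(t),\qquad
 \xi_t(\Lambda\cap\fn(t))\subset\fa .
\end{equation}
We keep this normalization for the rest of the section.

For $t\in R^k$, put $\Gamma_t=\Gamma\cap N_t(K)$ and
$\psi_t(\exp Y)=\psi_v(\xi_t(Y))$. Then $\psi_t$ is a character of
$N_t(F)$ that is trivial on $\Gamma_t$. For $\Psi\in C_c^\infty(F^r)$,
define, in the coordinates \eqref{eq:coordinates},
\[
 \Psi_t(u)=\psi_v(\xi_t(Y))^{-1}\Psi(x(t,u)),\qquad
 (E_t\Psi)(u)=\sum_{\gamma\in\Gamma_t\backslash\Gamma}\Psi_t(\gamma u).
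\]
The sum is locally finite, so $E_t\Psi\in C^\infty(\Gamma\backslash U(F))$.

\begin{lemma}\label{lem:unfolding}
Let $t\in R^k$. Then $\cP_t(\varphi_\Phi)\ne0$ for some $\Phi$ if and only
if $\bar\mu(E_t\Psi)\ne0$ for some $\Psi$.
\end{lemma}

\begin{proof}
Put $J_t=J\cap N_t(\A^v)$. Strong approximation gives
\[
 N_t(K)\backslash N_t(\A)/J_t=\Gamma_t\backslash N_t(F).
\]
The group $J_t$ fixes $\varphi_\Phi$. By \eqref{eq:integral}, the
character $\psi\circ\xi_t\circ\log$ is trivial on $J_t$. So, for a
suitable Haar measure on $N_t(F)$, equations \eqref{eq:open-cell} and
\eqref{eq:descent} give
\[
 \cP_t(\varphi_\Phi)
 =\int_{\Gamma_t\backslash N_t(F)}\psi_t(g)^{-1}\mu(g\Phi)\,dg
 =\bar\mu\Bigl(u\mapsto\int_{\Gamma_t\backslash N_t(F)}
   \psi_t(g)^{-1}\sum_{\gamma\in\Gamma}\Phi(g^{-1}\gamma u)\,dg\Bigr).
\]
The interchange is valid because the integral is a finite sum. Unfolding
the sum over $\Gamma_t$, the function inside $\bar\mu$ becomes
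$\sum_{\gamma\in\Gamma_t\backslash\Gamma}\Phi^\flat(\gamma u)$, where
\[
 \Phi^\flat(u)=\int_{N_t(F)}\psi_t(g)^{-1}\Phi(g^{-1}u)\,dg .
\]
As $\Phi$ varies, $\Phi^\flat$ runs over all locally constant functions
that transform on the left by $\psi_t^{-1}$ and have compact support
modulo $N_t(F)$. By \eqref{eq:coordinates}, these are exactly the
functions $\Psi_t$.
\end{proof}

\subsection{The phase is polynomial}

Let $V$ and $V'$ be vector spaces over $\Fp$. We say that a map
$P:V\to V'$ has \emph{degree at most $d$} if, for all $m$ and all
$w_1,\dots,w_m\in V$, there are $a_S\in V'$ such that
\begin{equation}\label{eq:degree}
 P\Bigl(\sum_i\eps_iw_i\Bigr)
 =\sum_{\substack{S\subset\{1,\dots,m\}\\|S|\le d}}a_S\,\eps_S
 \quad\text{for all }\eps\in\{0,1\}^m,
 \qquad\text{where }\eps_S=\prod_{i\in S}\eps_i .
\end{equation}
Constant maps have degree $0$, and additive maps have degree at most $1$.
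Composing with an additive map $V'\to V''$ does not increase the degree.
For maps into the field $F$, degrees add under multiplication. Thus a
polynomial of degree $e$ with coefficients in $F$, evaluated at $F$-valued
maps of degree at most $d$, has degree at most $de$.

The ring $R$ is discrete and cocompact in $F$. Choose a compact open
subgroup $D_0\subset F$ with $D_0\cap R=0$. The subgroup $R+D_0$ has
finite index in $F$, and $F$ is a vector space over $\Fp$. We can
therefore enlarge $D_0$ to a compact open subgroup $D$ with
\[
 F=R\oplus D .
\]
Let $\lfloor\cdot\rfloor:F\to R$ and $\{\cdot\}:F\to D$ be the two
projections. Both are additive.

Call $\Psi\in C_c^\infty(F^r)$ \emph{elementary} if there are $z\in F^r$
and a continuous character $\omega$ of $D^r$ such that $\Psi$ is supported
on $z+D^r$ and equals $\omega(x-z)$ there. By Fourier analysis on $D^r$,
the elementary functions span $C_c^\infty(F^r)$. Put $\zeta=e^{2\pi i/p}$.

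\begin{proposition}\label{prop:phase}
Let $\Psi$ be elementary. There is an integer $d\ge1$ such that, for every
$u\in U(F)$,
\[
 (E_t\Psi)(u)=\zeta^{P_u(t)}\qquad(t\in R^k)
\]
for a map $P_u:R^k\to\Fp$ of degree at most $d$.
\end{proposition}

\begin{proof}
Fix $u$, and write $z=(z_{l+1},\dots,z_n)$. For $t\in R^k$, put
$u_n(t)=u$. For $j=n,n-1,\dots,l+1$ define successively
\begin{equation}\label{eq:reduction}
 \rho_j(t)=\bigl\lfloor x_j(t,u_j(t))-z_j\bigr\rfloor,\qquad
 u_{j-1}(t)=\exp\bigl(-\rho_j(t)b_j(t)\bigr)\,u_j(t).
\end{equation}
By \eqref{eq:integral}, each $\exp(-\rho_j(t)b_j(t))$ belongs to $\Gamma$.
By \eqref{eq:triangular}, the step with index $j$ moves the coordinate
$x_j$ into $z_j+D$ and leaves $x_i$ unchanged for $i>j$. Hence
\[
 u_l(t)\in\Gamma u,\qquad x(t,u_l(t))\in z+D^r .
\]

Suppose that $\gamma\in\Gamma$ also satisfies
$x(t,\gamma u_l(t))\in z+D^r$. Assume that $\log\gamma\in\fn_j(t)$ for
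some $j>l$. The coefficient of $b_j(t)$ in $\log\gamma$ lies in $R$ by
\eqref{eq:integral}, and it lies in $D$ by \eqref{eq:triangular}. So it is
zero, and $\log\gamma\in\fn_{j-1}(t)$. Descending induction gives
$\gamma\in\Gamma_t$. Therefore exactly one term of the Poincar\'e series
is nonzero, and
\begin{equation}\label{eq:one-term}
 (E_t\Psi)(u)=\psi_v\bigl(\xi_t(Y(t))\bigr)^{-1}\,
 \omega\bigl(\{x(t,u_l(t))-z\}\bigr).
\end{equation}
Here $Y(t)$ is the component $Y$ of $u_l(t)$ in \eqref{eq:coordinates},
and $\{\cdot\}$ is applied to each coordinate.

The coordinates of $\log u_n(t)$ are constant in $t$, and the coordinates
of $t$ are additive maps $R^k\to F$. Each step of \eqref{eq:reduction}
applies fixed polynomials and the additive map $\lfloor\cdot\rfloor$. By
induction, the coordinates of $\log u_j(t)$ are maps $R^k\to F$ whose
degrees are bounded independently of $u$. The same then holds for
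$\xi_t(Y(t))$ and $x(t,u_l(t))$. Finally, $\psi_v$ and
$\omega\circ\{\cdot\}$ are homomorphisms into the group of $p$-th roots of
unity. The assertion follows from \eqref{eq:one-term}.
\end{proof}

\section{Semicontinuity of periods}\label{sec:semicontinuity}

For $w_1,\dots,w_m$ in an abelian group and $\eps\in\{0,1\}^m$, write
$\eps\cdot w=\sum_i\eps_iw_i$ and $|\eps|=\sum_i\eps_i$.

\begin{lemma}\label{lem:cube}
Let $P:V\to\Fp$ have degree at most $d$, where $d\ge1$. For all
$w_1,\dots,w_m\in V$,
\[
 \Bigl|\sum_{\eps\in\{0,1\}^m}(-1)^{|\eps|}\zeta^{P(\eps\cdot w)}\Bigr|_p
 \le p^{-m/(d(p-1))}.
\]
\end{lemma}

\begin{proof}
Since $\eps_S\in\{0,1\}$, equation \eqref{eq:degree} gives
\[
 \zeta^{P(\eps\cdot w)}=\prod_{|S|\le d}\bigl(1+(\zeta^{a_S}-1)\eps_S\bigr).
\]
Expand the product. A collection $\mathcal S$ of subsets contributes
$\eps_I\prod_{S\in\mathcal S}(\zeta^{a_S}-1)$, where $I$ is the union of
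the members of $\mathcal S$. The alternating sum of $\eps_I$ vanishes
unless $I=\{1,\dots,m\}$. In that case $\mathcal S$ has at least $m/d$
members. Each factor satisfies $|\zeta^{a_S}-1|_p\le p^{-1/(p-1)}$, and
the ultrametric inequality finishes the proof.
\end{proof}

\begin{theorem}\label{thm:semicontinuity}
Let $\pi$ be cuspidal and ordinary at $v$. Let $(\fn(t),\xi_t)$,
$t\in K^k$, be a polynomial family such that $\cP_0$ is nonzero on
$\pi^\circ$. Then there are a nonzero $c\in R$ and $\kappa>0$ such that,
for every finite subgroup $V\subset cR^k$,
\[
 \#\{t\in V:\cP_t|_\pi\ne0\}\ge\kappa|V| .
\]
In particular, if $k\ge1$, then $\cP_t$ is nonzero on $\pi$ for infinitely
many $t$.
\end{theorem}

\begin{proof}
Choose $\varphi^v$ such that $\cP_0(j(\Phi)\otimes\varphi^v)\ne0$ for some
$\Phi$. Normalize the family as in Section~\ref{subsec:normalization}.
This replaces $t$ by $ct$, so it remains to treat finite subgroups
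$V\subset R^k$. By Lemma~\ref{lem:unfolding} and linearity, there is an
elementary $\Psi$ for which the function
\[
 H(t)=\bar\mu(E_t\Psi)\qquad(t\in R^k)
\]
satisfies $H(0)\ne0$.

Let $d$ be as in Proposition~\ref{prop:phase}. Choose $m\ge1$ with
$Mp^{-m/(d(p-1))}<|H(0)|_p$. For any $w_1,\dots,w_m\in R^k$, apply
Lemma~\ref{lem:cube} to each $P_u$ and then use \eqref{eq:bounded}. We
obtain
\[
 \Bigl|\sum_{\eps\in\{0,1\}^m}(-1)^{|\eps|}H(\eps\cdot w)\Bigr|_p
 \le Mp^{-m/(d(p-1))}<|H(0)|_p .
\]
The term with $\eps=0$ is $H(0)$. Hence $H(\eps\cdot w)\ne0$ for at least
one $\eps\ne0$.

Now choose $w_1,\dots,w_m$ independently and uniformly in $V$. For each of
the $2^m-1$ nonzero vectors $\eps$, the element $\eps\cdot w$ is uniformly
distributed in $V$. So $H$ is nonzero on at least $|V|/(2^m-1)$ elements
of $V$. By Lemma~\ref{lem:unfolding}, $\cP_t$ is nonzero on $\pi$ for each
of these elements. The last assertion holds because $R$ has arbitrarily
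large finite subgroups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:steinberg}]
Suppose that $x$ is a rational element of the geometric orbit of $f$.
After conjugation by $G(K)$ it has the same cocharacter $\nu$ as $f$, and
$\cF_x$ factors through the constant term along $\exp\g_{\ge3}$. This
proves one implication.

Conversely, suppose that this constant term is nonzero on $\pi$. Fourier
expansion on the abelian quotient $\exp\g_{\ge2}/\exp\g_{\ge3}$ gives
$x_0\in\g_{-2}$ such that $\cP_{\g_{\ge2},\xi_{x_0}}$ is nonzero on $\pi$.
By Lemma~\ref{lem:open-cell} we have $\pi=\pi^\circ$. Identify $\g_{-2}$
with $K^k$, and apply Theorem~\ref{thm:semicontinuity} to the family
$(\g_{\ge2},\xi_{x_0+t})$. This gives the last assertion, with
$\mathcal L=cR^k$.

The complement of the open $G_0$-orbit in $\g_{-2}$ lies in a
hypersurface, say of degree $e$. If $V_1\subset cR$ is a finite subgroup,
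then this hypersurface contains at most a proportion $e/|V_1|$ of the
points of $x_0+V_1^k$. For large $V_1$ we therefore find a rational $x$ in
the open orbit with $\cP_{\g_{\ge2},\xi_x}|_\pi\ne0$. Such an $x$ is
geometrically $G_0$-conjugate to $f$. It has cocharacter $\nu$, and this
period is $\cF_x$.
\end{proof}

\section{Degeneration to a Whittaker coefficient}\label{sec:degeneration}

\begin{proposition}\label{prop:degeneration}
Let $\pi$ be cuspidal and ordinary at $v$. Let $\eta$ be a linear form on
$\fu$ such that $\theta=\eta^{(1)}$ is generic and $W_\theta|_\pi\ne0$.
Let $\fn\subset\fu$ be a subalgebra with $\eta([\fn,\fn])=0$. Then
$\cP_{\fn,\,t^{-2}\eta}$ is nonzero on $\pi$ for infinitely many
$t\in K^\times$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:saturation} to
$\mathfrak m=\Ad(\lambda(t))^{-1}(\fn\otimes K(t))$. For $Y\in\fu$ with
components $Y^{(i)}\in\fu^{(i)}$, put
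\[
 \xi_t(Y)=t^{-2}\eta\bigl(\Ad(\lambda(t))Y\bigr)
 =\sum_{i\ge1}t^{2i-2}\eta(Y^{(i)}).
\]
This form is polynomial in $t$ and vanishes on
$[\mathfrak m,\mathfrak m]$, so we obtain a polynomial family. The map
$\Ad(\lambda(t))$ is invertible over $K[t,t^{-1}]$. Hence, for
$t\in K^\times$, the datum $(\fn(t),\xi_t)$ is the conjugate of
$(\fn,t^{-2}\eta)$ by $\lambda(t)^{-1}\in T(K)$. At $t=0$ the datum is
$(\fn(0),\theta|_{\fn(0)})$.

We claim that $\cP_0$ is nonzero on $\pi^\circ$. In the chain
\[
 \fn(0)=\fn_l(0)\subset\dots\subset\fn_n(0)=\fu,
\]
each term is an ideal in the next. So $\cP_{\fn_j(0),\theta}(\varphi)$ is
an integral of the values of $\cP_{\fn_{j-1}(0),\theta}$ on
$U(\A)$-translates of $\varphi$. The space $\pi^\circ$ is $U(\A)$-stable.
If $\cP_0$ vanished on $\pi^\circ$, then $W_\theta$ would vanish on
$\pi^\circ$, contrary to Lemma~\ref{lem:open-cell}. This proves the claim,
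and Theorem~\ref{thm:semicontinuity} now applies.
\end{proof}

For $\alpha\in\Delta$, let $\fr_\alpha\subset\fu$ be the nilradical of the
standard maximal parabolic $K$-subgroup attached to $\alpha$. Over
$\overline K$ it is spanned by the root spaces of the positive roots that
involve a simple root in $\alpha$. Every such root is obtained from a
simple root in $\alpha$ by successively adding simple roots, with all
partial sums being roots. The structure constants that occur are nonzero
by the hypothesis on $p$. Hence $\fr_\alpha$ is the ideal of $\fu$
generated by $\fu_\alpha$. Every nilradical of a proper parabolic
$K$-subgroup containing $B$ contains some $\fr_\alpha$.

\begin{proof}[Proof of Theorem~\ref{thm:periods}]
It is clear that (3) implies (2). If (1) fails, then every period in (2)
factors through a constant term, and so it vanishes on cusp forms. Thus
(2) implies (1).

Assume (1). The extensions of $\xi$ to linear forms on $\fu$ form an
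affine space over $K$. For each $\alpha$, the extensions that vanish on
$\fr_\alpha$ form an empty or proper affine subspace. Indeed, otherwise
$\fr_\alpha\subset\fn$ and $\xi(\fr_\alpha)=0$. Since $K$ is infinite,
there is an extension $\eta$ that is nonzero on every $\fr_\alpha$.

The span of the $U$-conjugates of $\fu_\alpha$ is stable under $\fu$, so
it contains $\fr_\alpha$. Therefore $\eta\circ\Ad(u)$ is nonzero on
$\fu_\alpha$ for all $u$ in a nonempty Zariski open subset of $U$. As
$U(K)$ is Zariski dense in $U$, we may conjugate $(\fn,\eta)$ by an
element of $U(K)$ and assume that $\eta^{(1)}$ is generic. This does not
affect (3), because $T_{\rm ad}(K)$ normalizes $U(K)$.

Let $\theta$ be a generic form with $W_\theta|_\pi\ne0$. Choose
$\tau\in T_{\rm ad}(K)$ carrying $\eta^{(1)}$ to $\theta$.
Proposition~\ref{prop:degeneration}, applied to $\tau\cdot(\fn,\eta)$,
gives (3). If $G$ is adjoint, then $\tau\in T(K)$, and conjugation by
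$\tau$ does not affect nonvanishing.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
We check that $(\g_{\ge2},\xi_f)$ satisfies condition (1) of
Theorem~\ref{thm:periods}. Suppose that $\fr_\alpha\subset\g_{\ge2}$ and
$\langle f,\fr_\alpha\rangle=0$. The simple roots in $\alpha$ have
positive weight for $\nu$, so $[\g_0,\fr_\alpha]\subset\fr_\alpha$. By
\eqref{eq:lefschetz},
\[
 \langle\g_{-2},\fr_\alpha\rangle=\langle[f,\g_0],\fr_\alpha\rangle
 =\langle f,[\g_0,\fr_\alpha]\rangle=0 .
\]
Hence $\fr_\alpha\subset\g_{\ge3}$. But \eqref{eq:lefschetz} also gives
$\g_{\le-3}\subset[\fu^-,\fu^-]$, so no simple root has weight at least
$3$. This is a contradiction.

By condition (3) and \eqref{eq:conic}, there is $\tau\in T_{\rm ad}(K)$
such that $\cF_{\Ad(\tau)f}$ is nonzero on $\pi$. If $G$ is adjoint, then
$\Ad(\tau)f$ lies in the rational orbit of $f$.
\end{proof}

\section{Rational Slodowy slices and proof of the main theorem}
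\label{sec:slices}

\subsection{The resolution of the slice}

Fix a nilpotent $f\in\g$, with $\nu$ dominant as in
Section~\ref{sec:setup}. Regarding vector spaces as affine $K$-varieties,
define
\[
 X=\{(gB^-,x)\in G/B^-\times(f+\g_{\ge-1}):\Ad(g)^{-1}x\in\fu^-\}.
\]
Let $X^\circ\subset X$ be the open subset on which $gB^-$ lies in the big
cell $UB^-/B^-$.

\begin{lemma}\label{lem:resolution}
The variety $X$ is smooth and geometrically irreducible, and $X^\circ$ is
$K$-isomorphic to an affine space. Every point of $X^\circ(K)$ has the
form $(uB^-,\Ad(u)y)$ with $u\in U(K)$ and
\begin{equation}\label{eq:general-position}
 y\in\fu^-\cap\bigl(\Ad(u_0)^{-1}f+\g_{\ge-1}\bigr)
 \qquad\text{for some }u_0\in(U\cap G_0)(K).
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in f+\g_{\ge-1}$. For $j\le0$, equation \eqref{eq:lefschetz} gives
$\g_{j-2}\subset[\g,x]+\g_{\ge j-1}$. By descending induction,
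$[\g,x]+\g_{\ge-1}=\g$. Thus the map
\[
 G\times^{B^-}\fu^-\longrightarrow\g/\g_{\ge-1}
\]
is smooth along its fiber over the class of $f$. This fiber is $X$, so $X$
is smooth.

Let $\mathbb G_m$ act on $X$ by
\[
 t\cdot(gB^-,x)=\bigl(\nu(t)gB^-,\ t^2\Ad(\nu(t))x\bigr).
\]
The second coordinate tends to $f$ as $t\to0$. Since $G/B^-$ is
projective, every geometric point of $X$ has a limit in the Springer fiber
over $f$. That fiber is connected \cite[\S10]{Jantzen}. Hence $X$ is
geometrically connected, and by smoothness it is geometrically
irreducible.

Write $u\in U$ as $u=u_1u_0$, with $u_1\in\exp\g_{\ge1}$ and
$u_0\in U\cap G_0$. The operator $\Ad(u_1)$ preserves $f+\g_{\ge-1}$. So
$(uB^-,\Ad(u)y)$ lies in $X$ exactly when $y$ satisfies
\eqref{eq:general-position} for this $u_0$. We have
$\Ad(u_0)^{-1}f\in\g_{-2}\subset\fu^-$. Therefore
\[
 (uB^-,\Ad(u)y)\longmapsto\bigl(u,\ y-\Ad(u_0)^{-1}f\bigr)
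\]
is an isomorphism from $X^\circ$ onto $U\times(\fu^-\cap\g_{\ge-1})$.
\end{proof}

\begin{lemma}\label{lem:curve}
For every $x_0\in X(K)$ there is a $K$-morphism $\sigma$ from a Zariski
open neighborhood of $0$ in the affine line to $X$ such that
$\sigma(0)=x_0$ and $\sigma(t)\in X^\circ$ for all but finitely many $t$.
\end{lemma}

\begin{proof}
Choose a nonzero function that is regular near $x_0$ and vanishes on
$X\setminus X^\circ$. The completed local ring at $x_0$ is a power series
ring over the infinite field $K$. So this function is nonzero on some line
through the origin in the formal coordinates. This gives a point of
$X(K[[t]])$ that reduces to $x_0$ and lies in $X^\circ(K((t)))$.

The points of $X(K[[t]])$ that reduce to $x_0$ form an open subset of
$X(K((t)))$ for the $t$-adic topology. Since $X^\circ$ is an affine space,
$X^\circ(K(t))$ is dense in $X^\circ(K((t)))$. Hence some point $\sigma$
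of $X^\circ(K(t))$ belongs to that open subset. Its coordinates in an
affine neighborhood of $x_0$ lie in $K(t)\cap K[[t]]$, so they are regular
at $t=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Choose $g\in G(K)$ with $\Ad(g)s_\theta\in S_f$. By \eqref{eq:slice},
\[
 x_0=(gB^-,\Ad(g)s_\theta)\in X(K).
\]
Let $\sigma$ be given by Lemma~\ref{lem:curve}. The translate
$gUB^-/B^-$ of the big cell is an open neighborhood of $gB^-$. So near
$t=0$ we can write
\[
 \sigma(t)=\bigl(g(t)B^-,\ \Ad(g(t))y_1(t)\bigr),
\]
where $g(t)\in gU$ and $y_1(t)\in\fu^-$ are rational in $t$ and regular at
$0$, with $g(0)=g$ and $y_1(0)=s_\theta$.

Choose $q\in K[t]$ with $q(0)=1$ such that
\[
 \theta(t)=q(t)^2\,\theta_{y_1(t)}
\]
is polynomial in $t$. Then $(\fu,\theta(t))$ is a polynomial family with
$\theta(0)=\theta$. By Lemma~\ref{lem:open-cell} and
Theorem~\ref{thm:semicontinuity}, the period $\cP_{\fu,\theta(t)}$ is
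nonzero on $\pi$ for infinitely many $t\in K$. For all but finitely many
$t$, the elements $g(t)$ and $y_1(t)$ are defined, $q(t)\ne0$, the form
$\theta(t)$ is generic, and $\sigma(t)\in X^\circ(K)$. Fix one value $t_0$
with all these properties.

By Lemma~\ref{lem:resolution}, we have $\sigma(t_0)=(uB^-,\Ad(u)y)$, where
$y$ and $u_0$ satisfy \eqref{eq:general-position}. The element
$b=u^{-1}g(t_0)$ lies in $B^-(K)$, and $y=\Ad(b)y_1(t_0)$. The group
$U^-$ does not change the component of height $-1$ of an element of
$\fu^-$. Thus $\theta_y$ is $T(K)$-conjugate to $\theta_{y_1(t_0)}$. The
latter form is conjugate to $\theta(t_0)$ under $\lambda(q(t_0))^{\pm1}$.
Consequently $\theta_y$ is generic and
\[
 W_{\theta_y}|_\pi\ne0 .
\]

Put $f'=\Ad(u_0)^{-1}f$. We have $y-f'\in\g_{\ge-1}$, and $\g_{\ge-1}$ is
orthogonal to $\g_{\ge2}$. So the linear form $\eta=\xi_y$ on $\fu$
restricts to $\xi_{f'}$ on $\g_{\ge2}$, and $\eta^{(1)}=\theta_y$.
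Proposition~\ref{prop:degeneration} gives $t\in K^\times$ such that
\[
 \cP_{\g_{\ge2},\,t^{-2}\xi_{f'}}|_\pi\ne0 .
\]
The element $u_0\in B(K)$ normalizes $\g_{\ge2}$ and carries $f'$ to $f$.
Conjugating by $u_0$ and applying \eqref{eq:conic}, we conclude that
$\cF_f$ is nonzero on $\pi$. \qed

\end{document}
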